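\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\Q}{\mathcal Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\title[Degree estimates for maps between spheres and hyperquadrics]
{Subquadratic degree estimates for maps between spheres and hyperquadrics
and extremal examples}
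\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a rational proper map from the unit ball of $\C^n$, $n\ge2$,
to that of $\C^N$ has degree at most $\big(\frac{N-1}{n-1}\big)^{n/(n-1)}$.
The best earlier bound was quadratic in $N$ for every $n$.
For nondegenerate maps between hyperquadrics and $n\ge3$, we determine the
largest degree up to a factor $1+o(1)$. For the underlying problem in
projective geometry we determine it exactly, in all dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Proper holomorphic self-maps of the unit disc are the finite Blaschke
products, and their degrees are arbitrary. The unit balls $\B^n\subset\C^n$
with $n\ge2$ behave differently. By a theorem of Alexander \cite{A}, their
proper self-maps are automorphisms. Forstneri\v c \cite{Fo} proved that a
proper holomorphic map $\B^n\to\B^N$ of class $C^{N-n+1}$ up to the boundary
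is rational, of degree at most $N^2(N-n+1)$. How large the degree can be has
since been a central question of the subject. D'Angelo conjectured the bounds
$2N-3$ for $n=2$ and $\frac{N-1}{n-1}$ for $n\ge3$. These were proved for
{\em monomial} maps by D'Angelo-Kos-Riehl \cite{DKR} and Lebl-Peters
\cite{LP}. There are also many results for special values of $N$, see e.g.\
\cite{Fa82,Fa86,HJ,HJX,AH} and the recent treatment of maps $\B^2\to\B^4$ by
Hu-Shi-Yuan \cite{HSY}. For {\em arbitrary} rational maps and arbitrary $N$,
the best estimate we know of in the literature is
\begin{equation}\label{old}
\deg f\le\frac{N(N-1)}{2(2n-3)},
\end{equation}
due to Meylan \cite{Me} for $n=2$ and to D'Angelo-Lebl \cite{DL09} in
general. The latter proof is a reduction to $n=2$, so the bound stays
quadratic in $N$ however large $n$ is.

Our first goal is to lower the exponent. Recall that, for fixed $r\ge1$,
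every positive integer $m$ has a unique expansion
\begin{equation}\label{expansion}
m=\binom{a_r}{r}+\binom{a_{r-1}}{r-1}+\cdots+\binom{a_s}{s},
\qquad a_r>\cdots>a_s\ge s\ge1.
\end{equation}
The Macaulay and Kruskal-Katona functions are, respectively,
$$
m^{\la r\ra}:=\sum_{i=s}^r\binom{a_i+1}{i+1},\qquad
m^{(r)}:=\sum_{i=s}^r\binom{a_i}{i+1},
$$
both being $0$ for $m=0$.

\begin{Thm}\label{balls}
Every rational proper map $f\colon\B^n\to\B^N$, $n\ge2$, satisfies
\begin{equation}\label{new}
\deg f\le\Big\lfloor\frac{N-1}{n-1}\Big\rfloor^{\la n-1\ra}
\le\Big(\frac{N-1}{n-1}\Big)^{\frac n{n-1}}.
\end{equation}
\end{Thm}

For $n=2$ the first inequality is Meylan's. For each $n\ge3$ it improves the
order of growth in \eqref{old}. For maps $\B^3\to\B^{101}$, for instance, the
bound drops from $1683$ to $180$. Combined with Forstneri\v c's theorem, it
gives a lower estimate for the target dimension:

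\begin{Cor}
If a proper holomorphic map $\B^n\to\B^N$, $n\ge2$, is of class $C^{N-n+1}$
up to the boundary, then its degree $d$ satisfies
$N\ge1+(n-1)\,d^{\,1-1/n}$.
\end{Cor}

Our second goal is the same problem for hyperquadrics of arbitrary signature.
(All hyperquadrics in this paper are Levi-nondegenerate.) Here D'Angelo-Lebl
\cite{DL11} showed that no bound holds without a further hypothesis. A natural
one is that the map be {\em nondegenerate}: the image of a generic Segre
variety spans a hyperplane (cf.\ Lamel \cite{La}). Under this hypothesis we
find both the exponent and the leading constant.

\begin{Thm}\label{quadrics}
Let $\Q\subset\PP^n$, $n\ge3$, be any hyperquadric, e.g.\ the sphere. Let
$\delta(N)$ be the largest degree of a nondegenerate rational map of $\Q$
into a hyperquadric in a projective space of dimension at most $N$. Then
$$
\delta(N)=\big(c_n+o(1)\big)\Big(\frac N2\Big)^{\frac n{n-1}}
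\quad\text{as }N\to\infty,
\qquad c_n:=\frac{\big((n-1)!\big)^{\frac1{n-1}}}{n}.
$$
\end{Thm}

In fact we treat all rational maps between hyperquadrics. Each of them is a
section of a canonical family of isotropic subspaces, its {\em envelope}, and
the degree of the envelope obeys the same bound. The free choice of a section
is thus the only source of unbounded degrees (see Theorem~\ref{hermitian}).
The envelope makes sense without any hermitian forms, and then its largest
possible degree is exactly $N^{(n-1)}$ (see Theorems~\ref{main}
and~\ref{sharp}).

We do not determine the largest degree of maps between balls, and we do not
claim that the exponent in \eqref{new} is optimal for them. Our examples show
that it cannot be lowered by an argument that ignores the signature of the
target.

The method starts from an idea used by Zaitsev \cite{Z} to obstruct
embeddings into hyperquadrics. The Segre varieties of a hyperquadric are
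hyperplanes, so a map into it satisfies linear relations along the Segre
varieties of the source, and weights keep track of how complicated these
relations become under differentiation. We restrict the relations to a
variable line and take as weight their degree along that line. The degree of
the map is then the sum of the weights of a basis of relations.
Differentiation with respect to the line raises the weight by at most one.
The main point is to count how many {\em new} relations appear at each step.
One new relation per step would give the quadratic bound. We show that their
number grows at least as fast as a polynomial ideal in $n$ variables.

Several other ingredients have earlier sources. The envelope is a variant of
the variety attached to a map in \cite{Fo}. The spans of images of linear
subspaces were studied by Faran \cite{Fa86} and Gao-Ng \cite{GN}.
Lemma~\ref{weight} is the infinitesimal step in the theorem of
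Grauert-M\"ulich \cite{GM}, see also \cite{OSS}. Differentiation with respect
to a generic linear form, as in Proposition~\ref{growth}, is familiar from the
theory of generic initial ideals \cite{Gr}. Estimates of Macaulay type have
been applied to rank and gap problems for CR maps, notably by
Grundmeier-Lebl-Vivas \cite{GLV} and in \cite{GN}.

In \S\ref{prelim} we define the envelope, state the general results and
deduce Theorems~\ref{balls} and~\ref{quadrics} from them. The algebraic
estimates are proved in \S\ref{algebra}. In \S\ref{relations} we apply them
to relations along lines and bound the degree of the envelope. Hermitian
forms enter in \S\ref{applications}. The extremal examples are constructed in
\S\ref{examples}.

\section{Preliminaries and further results}\label{prelim}

Throughout the paper
$$
n\ge2,\qquad r:=n-1,\qquad E:=\C^{n+1},\qquad V:=\C^{N+1}.
$$
The word {\em generic} refers to a nonempty Zariski open set. We represent a
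rational map $\PP^n\dashrightarrow\PP^N$ by a homogeneous polynomial map
$F\colon E\to V$ whose components have no common factor. Their degree is
$\deg F$. For a map $f=p/q$ between balls, written in lowest terms, this is
$\max(\deg p,\deg q)$. For $\zeta\in E^*$ and $z\in E$ we write
$\zeta^\circ\subset E$ and $z^\circ\subset E^*$ for the annihilators. Lines in
$\PP^n$ are identified with $2$-dimensional subspaces of $E$.

Given $F$, let $\Omega\subset E^*\setminus\{0\}$ be the Zariski open set on
which $\dim\spa F(\zeta^\circ)$ is maximal. For generic $z$ put
\begin{equation}\label{envelope}
K_z:=\bigcap_{\zeta\in\Omega\cap z^\circ}\spa F(\zeta^\circ)\subset V.
\end{equation}
Clearly $F(z)\in K_z$. By Lemma~\ref{G} below, $z\mapsto K_z$ is a rational
map of $\PP^n$ into a Grassmannian. It is therefore regular outside a set of
codimension at least $2$, and we write $K_z$ for its value at any regular
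point.

\begin{Def}
The map $K$ is the {\em envelope} of $F$. Its {\em rank} is
$\kappa:=\dim K_z$, and $\deg K$ is the degree of its composition with the
Pl\"ucker embedding. We call $F$ {\em Segre determined} if $\kappa=1$. In this
case $K=F$ as maps to $\PP^n$'s target $\PP^N$.
\end{Def}

For a line $L$ on which $K$ is regular, let $K(L)\subset V$ be the sum of the
spaces $K_z$, $z\in L\setminus\{0\}$. We put
$$
\ell:=\dim K(L)-\kappa\quad\text{for generic }L.
$$
If $F$ is Segre determined, $\ell$ is the dimension of the projective span of
the image of a generic line.

\begin{Thm}\label{main}
The envelope of any rational map $\PP^n\dashrightarrow\PP^N$ satisfies
$$
\deg K\le\ell^{\la r\ra}\le(N+1-\kappa)^{(r)}\le N^{(r)}.
$$
\end{Thm}

A {\em hyperquadric} $\Q\subset\PP^n$ is the zero set of a nondegenerate
indefinite hermitian form $\la\,,\ra$ on $E$. It is a sphere if the signature
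is $(n,1)$. The {\em Segre variety} of $w\in E\setminus\{0\}$ is the hyperplane
$$
S_w:=\zeta_w^\circ,\qquad\text{where }\zeta_w:=\la\,\cdot\,,w\ra.
$$
Let $\Q'\subset\PP^N$ be defined by $\la\,,\ra'$. If $F$ sends $\Q$ into
$\Q'$, then complexification gives the usual invariance of Segre varieties:
\begin{equation}\label{segre}
\la z,w\ra=0\quad\Longrightarrow\quad\la F(z),F(w)\ra'=0.
\end{equation}
Thus $\spa F(S_w)\subset F(w)^\perp$, and $F$ is {\em nondegenerate} if
equality holds for generic $w$.

\begin{Thm}\label{hermitian}
Let $F$ be a rational map sending $\Q\subset\PP^n$ into $\Q'\subset\PP^N$.
\begin{enumerate}
\item[(i)] Every rational map $F'$ with $F'(z)\in K_z$ for generic $z$ also
sends $\Q$ into $\Q'$. If $\kappa\ge2$, the degrees of these maps are
unbounded.
\item[(ii)] If $F$ is nondegenerate, or if $\Q'$ is a sphere, then $F$ is
Segre determined.
\item[(iii)] If $n\ge3$, then $\ell\le\frac{N-1}2$.
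\item[(iv)] If $\Q$ and $\Q'$ are spheres, then $\ell\le\frac{N-1}{n-1}$.
\end{enumerate}
\end{Thm}

\begin{Thm}\label{sharp}
\begin{enumerate}
\item[(i)] For all $N\ge n$ there is a Segre determined map
$\PP^n\dashrightarrow\PP^N$ of degree $N^{(r)}$.
\item[(ii)] Let $\Q\subset\PP^n$ be any hyperquadric, $k\ge1$ and
$m:=\binom{k+r}r$. There is a nondegenerate rational map of degree
$\binom{k+r}{r+1}+k$ sending $\Q$ into the hyperquadric of signature $(m,m)$
in $\PP^{2m-1}$.
\end{enumerate}
\end{Thm}

\begin{Rem}
It is instructive to compare with two known cases. For $n\le N\le2n-2$ we have
$N^{(r)}=1$, and we recover Faran's linearity theorem \cite{Fa86} for rational
maps. For $n=2$ we have $N^{(r)}=\binom N2$. Hence Meylan's bound is attained
for every $N\ge2$ in the class of Segre determined maps. Its quadratic order is
attained by nondegenerate maps of the sphere in $\C^2$ into hyperquadrics,
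since Theorem~\ref{sharp}(ii) gives degree $k(k+3)/2$ for $N=2k+1$.
\end{Rem}

We shall see in Lemma~\ref{numerical} that $m^{(r)}$ and $m^{\la r\ra}$ are
nondecreasing in $m$, and that
\begin{equation}\label{size}
m^{\la r\ra}\le m^{\frac n{n-1}},\qquad
m^{(r)}\sim m^{\la r\ra}\sim c_n\,m^{\frac n{n-1}}\quad(m\to\infty).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{balls}]
The homogenization $F$ of $f$ sends the sphere into the sphere. By
Theorem~\ref{hermitian}(ii),(iv) we have $K=F$ and
$\ell\le\lfloor\frac{N-1}{n-1}\rfloor$. Now apply Theorem~\ref{main} and
\eqref{size}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quadrics}]
Theorems~\ref{main} and~\ref{hermitian}(ii),(iii) give
$\delta(N)\le\lfloor\frac{N-1}2\rfloor^{\la r\ra}$. For the lower bound, take
the largest $k$ such that $m=\binom{k+r}r$ satisfies $2m-1\le N$. Then
$m\sim N/2$, and Theorem~\ref{sharp}(ii) gives
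$\delta(N)\ge\binom{k+r}{r+1}=m^{(r)}$. By \eqref{size}, both bounds have the
asserted asymptotics.
\end{proof}

\section{Some algebraic estimates for spaces of polynomials}\label{algebra}

\subsection{Lexicographic segments}

For $m$ as in \eqref{expansion} put
$$
m^+:=\sum_{i=s}^r\binom{a_i+1}{i},\qquad 0^+:=0.
$$
This is again an expansion of the form \eqref{expansion}. Together with
Pascal's rule, this gives
\begin{equation}\label{pascal}
m^{\la r\ra}=m+m^{(r)}=(m^+)^{(r)}.
\end{equation}
Order the monomials of degree $e$ in $x_1,\ldots,x_n$ lexicographically,
starting with $x_1^e$. The set $U$ of the first $m$ of them is called a
{\em segment}. It is {\em stable}: replacing a factor $x_j$ of a monomial of
$U$ by $x_i$ with $i<j$ gives a monomial of $U$. The next two lemmas are
elementary facts about segments, which we prove in the form needed.

\begin{Lem}\label{segment}
The exponents of $x_n$ in the monomials of $U$ add up to $m^{(r)}$. The set
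$x_1U\cup\cdots\cup x_nU$ has at least $m^+$ elements.
\end{Lem}

\begin{proof}
Put $k_i:=a_i-i$, so that $k_r\ge\cdots\ge k_s\ge0$. Since $x_1U$ is the
segment of the same size in degree $e+1$, we may assume $e>k_r$. Define
monomials $u_r,\ldots,u_s$ by
$$
u_r:=x_1^{e-k_r},\qquad
u_{i-1}:=u_i\,x_{n-i}^{-1}\,x_{n-i+1}^{\,k_i-k_{i-1}+1}.
$$
Then $\deg u_i=e-k_i$, and $u_i$ involves only $x_1,\ldots,x_{n-i}$. Let the
$i$th block consist of the products of $u_i$ with all monomials of degree $k_i$
in $x_{n-i},\ldots,x_n$. It has $\binom{k_i+i}{i}=\binom{a_i}i$ elements. The
blocks for $i=r,\ldots,s$ are consecutive intervals in the lexicographic
order, the first starting with $x_1^e$. Hence they form a partition of $U$.
By symmetry in the $i+1$ variables, the exponents of $x_n$ in the $i$th block
add up to $\frac{k_i}{i+1}\binom{k_i+i}i=\binom{a_i}{i+1}$. This proves the
first claim.

Raising $e$ and all $k_i$ by one does not change the $u_i$. The resulting
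blocks are disjoint, have $m^+$ elements in total, and lie in
$x_1U\cup\cdots\cup x_nU$.
\end{proof}

\begin{Lem}\label{numerical}
The functions $m^{(r)}$ and $m^{\la r\ra}$ are nondecreasing and satisfy
\eqref{size}.
\end{Lem}

\begin{proof}
Monotonicity follows from Lemma~\ref{segment} and \eqref{pascal}. For
$m=\binom{k+r}r$ the two functions equal $\binom{k+r}{r+1}$ and
$\binom{k+r+1}{r+1}$. This gives the asymptotics along these $m$, and then for
all $m$ by monotonicity.

To prove the inequality, identify a monomial of $U$ with its exponents
$(\alpha_2,\ldots,\alpha_n)\in\N^r$, and put
$$
\Sigma:=\{(\alpha_2,\ldots,\alpha_{n-1},i,j)\in\N^{r+1}:
(\alpha_2,\ldots,\alpha_{n-1},i+j)\in U\}.
$$
By Lemma~\ref{segment}, $|\Sigma|=m+m^{(r)}=m^{\la r\ra}$. Deleting any one
coordinate of a point of $\Sigma$ gives a point of $U$. Indeed, the resulting
monomial is obtained from a monomial of $U$ by replacing some variables by
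earlier ones. The Loomis-Whitney inequality \cite{LW} states that $|\Sigma|^r$
is at most the product of the cardinalities of these $r+1$ projections. Hence
$|\Sigma|^r\le m^{r+1}$.
\end{proof}

Let $T$ be the vector space with basis $x_1,\ldots,x_n$. Macaulay's theorem
(\cite{Ma}, see also \cite{Gr}) states that, among all subspaces
$B\subset\Sym^eT$ of a given dimension, the span of a segment minimizes the
dimension of $T\cdot B\subset\Sym^{e+1}T$. With Lemma~\ref{segment} we obtain
\begin{equation}\label{macaulay}
\dim(T\cdot B)\ge(\dim B)^+.
\end{equation}
It is essential for us that the right-hand side does not depend on $e$.

\subsection{Polynomials divisible by a moving linear form}

\begin{Pro}\label{growth}
Let $A(v)\subset A'(v)\subset\Sym^eT$, $e\ge1$, be holomorphic families of
subspaces of constant dimensions, with $v$ in a nonempty open subset of
$T\setminus\{0\}$. Suppose that
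\begin{enumerate}
\item[(a)] every element of $A(v)$ is divisible by $v$;
\item[(b)] the first derivatives in $v$ of local holomorphic sections of $A$
are sections of $A'$.
\end{enumerate}
Then $\dim A'(v)\ge(\dim A(v))^+$.
\end{Pro}

\begin{proof}
After shrinking the open set, each of the families
$$
A^k(v):=A(v)\cap v^k\Sym^{e-k}T,\qquad 1\le k\le e,
$$
has constant dimension and so is a hol\-o\-mor\-phic vector bundle. Fix a
point $v_0$ and choose the basis of $T$ so that $x_n=v_0$. For $P\ne0$, let
$\ini P$ be the sum of the terms of $P$ of lowest order in $x_n$. For a space
of polynomials, let $\ini$ denote the span of these initial forms. This
operation preserves dimension. By (a), we have $\ini A(v_0)=x_nB$ for a
subspace $B\subset\Sym^{e-1}T$. In view of \eqref{macaulay}, it suffices to
prove that
\begin{equation}\label{inclusion}
x_iB\subset\ini A'(v_0),\qquad i=1,\ldots,n.
\end{equation}
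For $i=n$ this holds because $A\subset A'$.

Let $i<n$, and let $P\in A(v_0)$ have initial form
$x_n^kg_0(x_1,\ldots,x_{n-1})$. Then $k\ge1$ and $P\in A^k(v_0)$. Extend $P$ to
a local holomorphic section of $A^k$. This section has the form $v^kg(v)$,
where $g$ is holomorphic with values in $\Sym^{e-k}T$ and $\ini g(v_0)=g_0$.
By (b), its derivative at $v_0$ in the direction $x_i$,
$$
k\,x_n^{k-1}x_i\,g(v_0)
+x_n^k\,\frac{d}{d\tau}\Big|_{\tau=0}g(v_0+\tau x_i),
$$
belongs to $A'(v_0)$. The initial form of this derivative is
$k\,x_i\,x_n^{k-1}g_0$. Since the polynomials $x_n^{k-1}g_0$ span $B$, we
obtain \eqref{inclusion}.
\end{proof}

\section{Linear relations along hyperplanes and lines}\label{relations}

\subsection{Relations along hyperplanes}

We first collect all linear relations satisfied by $F$ along hyperplanes into
one polynomial identity.

\begin{Lem}\label{G}
There is a polynomial map $G\colon E^*\to V^*$, homogeneous of some degree
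$e\ge1$ (possibly the zero map), such that for generic $z$,
\begin{equation}\label{kernel}
K_z=\{x\in V: G(\zeta)x=0\text{ for all }\zeta\in z^\circ\}.
\end{equation}
In particular, $K$ is a rational map. At every regular point $z$ of $K$,
\begin{equation}\label{GK}
G(\zeta)K_z=0\quad\text{for all }\zeta\in z^\circ.
\end{equation}
\end{Lem}

\begin{proof}
For $\zeta\ne0$, a covector $\lambda\in V^*$ annihilates $F(\zeta^\circ)$ if
and only if $\lambda F(\zeta(a)b-\zeta(b)a)=0$ for all $a,b\in E$. This is a
linear system for $\lambda$ whose coefficients are homogeneous polynomials in
$\zeta$ of one degree, and its rank is constant on $\Omega$. By Cramer's rule,
there are polynomial solutions $G_1(\zeta),\ldots,G_c(\zeta)$, homogeneous of a
common degree $e'$, that span all solutions for generic $\zeta$. If $z$ is
generic, such $\zeta$ are dense in $z^\circ$. Hence $x\in K_z$ if and only if
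all $G_i(\zeta)x$ vanish identically on $z^\circ$.

Write $z=(z_0,\ldots,z_n)$ and assume $z_0\ne0$, so that
$\zeta_1,\ldots,\zeta_n$ are coordinates on $z^\circ$. Put
$$
G(\zeta):=\sum_{i=1}^c\zeta_1^{\,i(e'+1)}\zeta_2^{\,(c-i)(e'+1)}G_i(\zeta).
$$
On $z^\circ$, different summands involve disjoint sets of powers of $\zeta_1$.
This proves \eqref{kernel}. Identity \eqref{GK} follows by continuity.
\end{proof}

We have no useful bound for $e$, and none will be needed.

\subsection{Relations along lines and their weights}

Let $z,v\in E$ span a line $L$ on which $K$ is regular. A {\em relation} along
$L$ is a $V^*$-valued polynomial $\lambda(t)$ such that
$$
\lambda(t)\,K_{z+tv}=0\quad\text{for all }t\in\C.
$$
Its {\em weight} is its degree in $t$. For $j\ge0$, let $\RR_j(z,v)$ be the
space of relations of weight less than $j$, so that $\RR_0=0$. Define
$$
Y_j(z,v):=\{x\in V:\lambda(0)x=0\text{ for all }\lambda\in\RR_j(z,v)\}
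$$
and $N_j:=\dim Y_j(z,v)-\kappa$. Then
$$
V=Y_0\supset K(L)=Y_1\supset Y_2\supset\cdots\supset K_z.
$$

\begin{Lem}\label{degree}
We have $N_j=0$ for $j>\deg K$, and $\deg K=\sum_{j\ge1}N_j$.
\end{Lem}

\begin{proof}
The annihilators of the values of $K$ form a subbundle of degree $-\deg K$ of
the trivial bundle with fiber $V^*$ over $\PP(L)\cong\PP^1$. By the
Birkhoff-Grothendieck theorem, this subbundle is isomorphic to
$\bigoplus_i\OO(-d_i)$. Here $d_i\ge0$ and $\sum d_i=\deg K$. The elements of
$\RR_j$ are the global sections of $\bigoplus_i\OO(j-1-d_i)$. Their values at
$t=0$ fill out the fibers of the summands with $d_i<j$. Hence
$N_j=\#\{i:d_i\ge j\}$, which gives both claims.
\end{proof}

The space $\RR_j(z,v)$ is defined by a linear system depending polynomially on
$(z,v)$, obtained by contracting $\lambda(t)$ with the Pl\"ucker vector of
$K_{z+tv}$. Its dimension is $\sum_i\max(j-d_i,0)$, and these dimensions for
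$j\le\deg K+1$ determine the $d_i$. Hence there is a nonempty Zariski open set
$\mathcal U\subset E\times E$ on which the $d_i$ are constant and all $\RR_j$
and $Y_j$ are holomorphic vector bundles. On $\mathcal U$ we have
$$
N_0=N+1-\kappa,\qquad N_1=\ell.
$$
For $w\in E$, denote by $\partial_w^z$ and $\partial_w^v$ the derivatives in
the direction $w$ with respect to $z$ and $v$ respectively.

\begin{Lem}\label{weight}
If $x(z,v)$ is a local holomorphic section of $Y_{j+1}$ over $\mathcal U$,
then $\partial^v_wx$ is a section of $Y_j$.
\end{Lem}

\begin{proof}
Let $\lambda=\lambda(t;z,v)$ be a local holomorphic section of $\RR_j$. For
fixed $t$, the vector $z+tv$ does not change when $(z,v)$ is replaced by
$(z-\tau tw,\,v+\tau w)$. Hence $\lambda(t;z-\tau tw,v+\tau w)$ annihilates the
fixed space $K_{z+tv}$ for all small $\tau$. Differentiating at $\tau=0$, we see
that
$$
\lambda':=\partial^v_w\lambda-t\,\partial^z_w\lambda
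$$
is again a relation. Its weight is less than $j+1$, so both $\lambda$ and
$\lambda'$ are sections of $\RR_{j+1}$. Therefore $\lambda(0)x=0$ and
$(\partial^v_w\lambda)(0)\,x=0$. Applying $\partial^v_w$ to the first identity
and using the second, we obtain $\lambda(0)\,\partial^v_wx=0$.
\end{proof}

\subsection{The degree of the envelope}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $(z,v_0)\in\mathcal U$ such that \eqref{kernel} holds at $z$. Choose a
complement $T$ of $\C z$ in $E$ containing $v_0$. Then $T$ is dual to
$z^\circ$, and $\Sym^eT$ is the space of forms of degree $e$ on $z^\circ$. By
\eqref{kernel}, the linear map
$$
\iota\colon V\to\Sym^eT,\qquad\iota(x):=G(\,\cdot\,)x\big|_{z^\circ},
$$
has kernel $K_z$. For $v\in T$ near $v_0$, put $A_j(v):=\iota(Y_j(z,v))$. These
are nested holomorphic families of dimensions $N_j$.

Let $L$ be spanned by $z$ and $v$. If $\zeta\in z^\circ$ and $\zeta(v)=0$, then
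$\zeta$ vanishes on $L$, and so $G(\zeta)K(L)=0$ by \eqref{GK}. This means that
every element of $A_1(v)$, and hence of $A_{j+1}(v)$ for any $j\ge0$, is
divisible by $v$. Since $\iota$ does not depend on $v$, Lemma~\ref{weight}
shows that derivatives of sections of $A_{j+1}$ are sections of $A_j$. Thus
Proposition~\ref{growth} applies and gives
$$
N_{j+1}^+\le N_j,\qquad j\ge0.
$$
By \eqref{pascal} and monotonicity, it follows that
\begin{equation}\label{step}
N_{j+1}+N_{j+1}^{(r)}=(N_{j+1}^+)^{(r)}\le N_j^{(r)},\qquad j\ge0.
\end{equation}
Summing over $j\ge1$, we get $\sum_{j\ge2}N_j\le N_1^{(r)}$. Hence, by
Lemma~\ref{degree},
$$
\deg K\le N_1+N_1^{(r)}=\ell^{\la r\ra}.
$$
Finally, \eqref{step} with $j=0$ reads $\ell^{\la r\ra}\le(N+1-\kappa)^{(r)}$.
The latter is at most $N^{(r)}$ because $\kappa\ge1$.
\end{proof}

\section{Applications to maps between hyperquadrics}\label{applications}

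In this section $F$ sends $\Q$ into $\Q'$. We first show that the envelope
inherits the identity \eqref{segre}.

\begin{Lem}\label{orthogonal}
If $K$ is regular at $z$ and $w$, and $\la z,w\ra=0$, then $K_z\perp K_w$.
\end{Lem}

\begin{proof}
The pairs $(z,w)$ of orthogonal nonzero vectors form a manifold that projects
submersively to both factors. By continuity, we may therefore assume that $z$
and $w$ are both generic. In particular, $\zeta_w\in\Omega$, the set
$\Omega\cap w^\circ$ is nonempty, and \eqref{envelope} holds at $z$ and at $w$.

Since $\zeta_w\in z^\circ$, we have $K_z\subset\spa F(S_w)$. On the other hand,
the vectors $y\in S_w$ with $\zeta_y\in\Omega$ are dense in $S_w$. For each of
them $\zeta_y\in w^\circ$, and so
$$
K_w\subset\spa F(S_y)\subset F(y)^\perp
$$
by \eqref{segre}. Hence $K_w$ is orthogonal to $\spa F(S_w)$, which contains
$K_z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hermitian}]
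(i) By Lemma~\ref{orthogonal} with $w=z$, the space $K_z$ is isotropic at every
point of $\Q$ where $K$ is regular. This gives the first claim. If
$\kappa\ge2$, choose polynomial sections $F_1,F_2$ of $K$ that are homogeneous
of the same degree and independent at a generic point. For any rational
function $h$ on $\PP^n$, let $F'$ be the map defined by $F_1+hF_2$. Then
$F'\wedge F_1=-h\,F'\wedge F_2$, so $\deg h\le\deg F'+\deg F_1$. Since $h$ is
arbitrary, $\deg F'$ is unbounded.

(ii) If $\Q'$ is a sphere, isotropic subspaces of $V$ have dimension at most
$1$, so $\kappa=1$. If $F$ is nondegenerate and $z$ is generic, then $K_z$ is
orthogonal to the hyperplane $\spa F(S_z)$ by Lemma~\ref{orthogonal}, and again
$\kappa=1$.

(iii) Since $n\ge3$, every line is orthogonal to some line. The pairs
$(L_1,L_2)$ of orthogonal lines form a fiber bundle over the Grassmannian of
lines under either projection. Hence there is such a pair with both lines
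generic. By Lemma~\ref{orthogonal}, $K(L_1)\perp K(L_2)$. As $\la\,,\ra'$ is
nondegenerate, we obtain $2(\ell+\kappa)\le N+1$.

(iv) Here $K=F$ by (ii). Take $p\ne0$ with $\la p,p\ra=0$. Take vectors
$v_1,\ldots,v_{n-1}\in p^\perp$ inducing an orthonormal basis of
$p^\perp/\C p$. The lines $L_i:=\spa(p,v_i)$ are tangent to $\Q$, and they are
orthogonal to $p$ and to each other. The tangent lines of the sphere form a
real hypersurface in the Grassmannian of lines, so they are Zariski dense. The
connected group $U(n)$ acts transitively on them. Hence, for each $i$, the set
of $g\in U(n)$ for which $gL_i$ is not generic is a proper real-analytic
subset. We may thus assume that all $L_i$ are generic; in particular,
$F(p)\ne0$.

By \eqref{segre}, the spaces $\spa F(L_i)/\C F(p)$ are pairwise orthogonal
subspaces of $F(p)^\perp/\C F(p)$. Each has dimension $\ell$, and the latter
space is positive definite of dimension $N-1$. Therefore $(n-1)\ell\le N-1$.
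\end{proof}

\section{Extremal examples}\label{examples}

\subsection{Segre determined maps of maximal degree}

Our maps will assign to a hyperplane of $E^*$ the unique member of a linear
system that vanishes on it.

\begin{proof}[Proof of Theorem~\ref{sharp}{\rm(i)}]
Let $x_0,\ldots,x_n$ be a basis of $E$ and put $E':=\spa(x_1,\ldots,x_{n-1})$.
Let $U$ be a segment of $N$ monomials in $x_1,\ldots,x_n$, of some degree $e$.
Write its elements as $u\,x_n^{k(u)}$, where $u$ is a monomial in
$x_1,\ldots,x_{n-1}$ and $k(u)=e-\deg u$. By Lemma~\ref{segment},
$$
D:=\sum_uk(u)=N^{(r)}\ge n^{(r)}=1.
$$
Since $U$ is stable, we have
\begin{equation}\label{stable}
\spa U=\sum_uu\cdot\Sym^{k(u)}(E'+\C x_n).
\end{equation}
Put $\widetilde U:=\sum_uu\cdot\Sym^{k(u)}E$. This is a space of forms of degree
$e$ on $E^*$, and $\dim\widetilde U\ge N+1$ because $D\ge1$. Restricting these
forms to $z^\circ$, we obtain the space
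$$
\EE_z:=\sum_uu\cdot\Sym^{k(u)}(E/\C z)\subset\Sym^e(E/\C z).
$$

If $z\notin E'$, then $E'$ embeds as a hyperplane in $E/\C z$. By
\eqref{stable}, the products $u\,y^{k(u)}$ form a basis of $\EE_z$ for any
$y\in E/\C z$ outside this hyperplane. Thus $\EE$ is a vector bundle of rank
$N$ on the complement of the subspace $\PP(E')$, which has codimension $2$. The
filtration of $\EE$ by the degree in $y$ does not depend on the choice of $y$.
The quotients $E/(E'+\C z)$ form the line bundle $\OO(1)$, so the associated
graded bundle is $\bigoplus_u\OO(k(u))$. Hence $\det\EE\cong\OO(D)$.

For each $z\notin E'$, the linear maps $\C^{N+1}\to\widetilde U$ that do not
induce a surjection onto $\EE_z$ form a subvariety of codimension $2$. By a
dimension count, a generic subspace $W\subset\widetilde U$ of dimension $N+1$
maps onto $\EE_z$ for all $z$ outside an algebraic set $Z\supset\PP(E')$ of
codimension at least $2$ in $\PP^n$. On $\PP^n\setminus Z$, the kernels of the
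maps $W\to\EE_z$ form a line bundle isomorphic to $(\det\EE)^{-1}=\OO(-D)$. By
Hartogs' theorem, its inclusion into $W$ is given by a homogeneous polynomial
map $A\colon E\to W$ of degree $D$. The components of $A$ have no common
factor, as $A$ has no zeros off $Z$. By construction,
\begin{equation}\label{A}
\C A(z)=\{P\in W:P|_{z^\circ}=0\}\quad\text{off }Z.
\end{equation}
In particular, every element of $\spa A(\zeta^\circ)$ vanishes at $\zeta$. By
\eqref{envelope}, the envelope of $A$ at a generic $z$ is thus contained in the
right-hand side of \eqref{A}. Hence $A$ is Segre determined.
\end{proof}

\subsection{Maps into hyperquadrics}

We now combine one of these maps with its dual.

\begin{proof}[Proof of Theorem~\ref{sharp}{\rm(ii)}]
Apply the preceding construction to the segment of all $m=\binom{k+r}r$
monomials of degree $k$. Then $\widetilde U=\Sym^kE$,
$\EE_z=\Sym^k(E/\C z)$, $\dim W=m+1$ and $D=\binom{k+r}{r+1}$. Given a basis
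$P_0,\ldots,P_m$ of $W$, write
$$
A(z)=\sum_{j=0}^mA_j(z)P_j,\qquad B_j(w):=\overline{P_j(\zeta_w)}.
$$
The $B_j$ are holomorphic forms of degree $k$, and by \eqref{A},
\begin{equation}\label{AB}
\la z,w\ra=0\quad\Longrightarrow\quad
\sum_{j=0}^mA_j(z)\overline{B_j(w)}=0.
\end{equation}

Choose the basis so that $A_0\not\equiv0$. For generic $z$, the span of
$P_1,\ldots,P_m$ then maps onto $\Sym^k(E/\C z)$. So these forms have no common
factor, and neither have $B_1,\ldots,B_m$. A linear change of $P_1,\ldots,P_m$
does not affect $A_0$. After a generic such change, $A_0$ and $B_1$ are coprime.

We claim that, for generic $w$, the only linear relations among the $A_j$ and
among the $B_j$ on $S_w$ are, respectively, the multiples of
\begin{equation}\label{unique}
\sum_j\overline{B_j(w)}\,A_j=0\qquad\text{and}\qquad
\sum_j\overline{A_j(w)}\,B_j=0.
\end{equation}
Indeed, $\sum c_jB_j$ vanishes on $S_w$ if and only if $\sum\bar c_jP_j$
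vanishes on $w^\circ$, so the claim for the $B_j$ follows from \eqref{A}. Next
let $\lambda\in W^*$ annihilate $A(S_w)$. At each point $z$ of
$\PP(S_w)\setminus Z$, it descends to $W/\C A(z)=\Sym^k(E/\C z)$. It therefore
extends uniquely to a functional $\lambda_z$ on $\Sym^kE$ that vanishes on
$z\cdot\Sym^{k-1}E$, and $\lambda_z$ is holomorphic in $z$. For generic $w$, the
set $Z\cap\PP(S_w)$ has codimension at least $2$ in $\PP(S_w)$ (it is empty if
$n=2$). Hence $z\mapsto\lambda_z$ extends to $\PP(S_w)$ and is constant. Its
value vanishes on $S_w\cdot\Sym^{k-1}E$, so it is a multiple of the evaluation
at $\zeta_w$. This proves the claim.

Define $F=(X,Y,\xi_2,\ldots,\xi_m,\eta_2,\ldots,\eta_m)\colon E\to\C^{2m}$ by
$$
X:=A_0B_1,\quad Y:=A_1B_1+A_0B_0,\quad\xi_j:=A_jB_1,\quad\eta_j:=A_0B_j.
$$
Then
$$
\operatorname{Re}\Big(Y\bar X+\sum_{j=2}^m\xi_j\bar\eta_j\Big)
=\operatorname{Re}\Big(\bar A_0B_1\sum_{j=0}^mA_j\bar B_j\Big).
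$$
The left-hand side is a hermitian form of signature $(m,m)$ evaluated at $F$.
The right-hand side vanishes on $\Q$ by \eqref{AB}. So $F$ sends $\Q$ into the
required hyperquadric.

An irreducible common factor of the components of $F$ would divide exactly one
of $A_0$ and $B_1$. In the first case it would divide all $A_j$, and in the
second all $B_j$. Both are impossible, so $\deg F=D+k$.

It remains to check that $F$ is nondegenerate. Let $w$ be generic. Then
$A_0(w)B_1(w)\ne0$, and $A_0$, $B_1$ remain coprime on $S_w$. It suffices to
show that the $2m-1$ components of $F$ other than $Y$ are linearly independent
on $S_w$. A relation among them has the form
$$
B_1\Big(\alpha A_0+\sum_{j\ge2}\beta_jA_j\Big)
+A_0\sum_{j\ge2}\gamma_jB_j=0\quad\text{on }S_w.
$$
By coprimality and comparison of degrees, $\sum_{j\ge2}\gamma_jB_j=cB_1$ on
$S_w$ for some constant $c$. This relation does not involve $B_0$, whereas the
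second relation in \eqref{unique} does. Hence all $\gamma_j$ vanish. Then
$\alpha A_0+\sum_{j\ge2}\beta_jA_j=0$ on $S_w$. This relation does not involve
$A_1$, whereas the first relation in \eqref{unique} does. Hence $\alpha$ and
all $\beta_j$ vanish as well.
\end{proof}

\begin{thebibliography}{DKR}

\bibitem[AH]{AH} A. Al Helal, {\em Degree of ball maps with maximum geometric
rank}, arXiv:2410.14959.

\bibitem[A]{A} H. Alexander, {\em Proper holomorphic mappings in $\C^n$},
Indiana Univ. Math. J. {\bf 26} (1977), 137--146.

\bibitem[DKR]{DKR} J.P. D'Angelo, \v S. Kos, E. Riehl, {\em A sharp bound for
the degree of proper monomial mappings between balls}, J. Geom. Anal. {\bf 13}
(2003), 581--593.

\bibitem[DL1]{DL09} J.P. D'Angelo, J. Lebl, {\em On the complexity of proper
holomorphic mappings between balls}, Complex Var. Elliptic Equ. {\bf 54}
(2009), 187--204.

\bibitem[DL2]{DL11} J.P. D'Angelo, J. Lebl, {\em Hermitian symmetric
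polynomials and CR complexity}, J. Geom. Anal. {\bf 21} (2011), 599--619.

\bibitem[Fa1]{Fa82} J.J. Faran, {\em Maps from the two-ball to the three-ball},
Invent. Math. {\bf 68} (1982), 441--475.

\bibitem[Fa2]{Fa86} J.J. Faran, {\em The linearity of proper holomorphic maps
between balls in the low codimension case}, J. Differential Geom. {\bf 24}
(1986), 15--17.

\bibitem[Fo]{Fo} F. Forstneri\v c, {\em Extending proper holomorphic mappings
of positive codimension}, Invent. Math. {\bf 95} (1989), 31--61.

\bibitem[GN]{GN} Y. Gao, S.-C. Ng, {\em A hyperplane restriction theorem for
holomorphic mappings and its application for the gap conjecture}, Math. Ann.
{\bf 388} (2024).

\bibitem[GM]{GM} H. Grauert, G. M\"ulich, {\em Vektorb\"undel vom Rang $2$
\"uber dem $n$-dimensionalen komplex-projektiven Raum}, Manuscripta Math.
{\bf 16} (1975), 75--100.

\bibitem[Gr]{Gr} M. Green, {\em Generic initial ideals}, in: Six Lectures on
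Commutative Algebra, Progr. Math. {\bf 166}, Birkh\"auser, 1998, 119--186.

\bibitem[GLV]{GLV} D. Grundmeier, J. Lebl, L. Vivas, {\em Bounding the rank of
Hermitian forms and rigidity for CR mappings of hyperquadrics}, Math. Ann.
{\bf 358} (2014), 1059--1089.

\bibitem[HSY]{HSY} T. Hu, M. Shi, P. Yuan, {\em Sharp degree bound for rational
proper maps from $\B^2$ to $\B^4$}, arXiv:2609.15698.

\bibitem[HJ]{HJ} X. Huang, S. Ji, {\em Mapping $\B^n$ into $\B^{2n-1}$},
Invent. Math. {\bf 145} (2001), 219--250.

\bibitem[HJX]{HJX} X. Huang, S. Ji, D. Xu, {\em A new gap phenomenon for proper
holomorphic mappings from $B^n$ into $B^N$}, Math. Res. Lett. {\bf 13} (2006),
515--529.

\bibitem[La]{La} B. Lamel, {\em Holomorphic maps of real submanifolds in complex
spaces of different dimensions}, Pacific J. Math. {\bf 201} (2001), 357--387.

\bibitem[LP]{LP} J. Lebl, H. Peters, {\em Polynomials constant on a hyperplane
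and CR maps of spheres}, Illinois J. Math. {\bf 56} (2012), 155--175.

\bibitem[LW]{LW} L.H. Loomis, H. Whitney, {\em An inequality related to the
isoperimetric inequality}, Bull. Amer. Math. Soc. {\bf 55} (1949), 961--962.

\bibitem[Ma]{Ma} F.S. Macaulay, {\em Some properties of enumeration in the
theory of modular systems}, Proc. London Math. Soc. {\bf 26} (1927), 531--555.

\bibitem[Me]{Me} F. Meylan, {\em Degree of a holomorphic map between unit
spheres from $\C^2$ to $\C^n$}, Proc. Amer. Math. Soc. {\bf 134} (2006),
1023--1030.

\bibitem[OSS]{OSS} C. Okonek, M. Schneider, H. Spindler, {\em Vector Bundles on
Complex Projective Spaces}, Progr. Math. {\bf 3}, Birkh\"auser, 1980.

\bibitem[Z]{Z} D. Zaitsev, {\em Obstructions to embeddability into hyperquadrics
and explicit examples}, Math. Ann. {\bf 342} (2008), 695--726.

\end{thebibliography}

\end{document}
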